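\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dLap}{\Delta_1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cp}{cap}

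\title[Rough and flat interfaces at depinning]{Rough and flat interfaces at the depinning transition in a field of periodic obstacles with random phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the semi-discrete quenched Edwards--Wilkinson model on $\Z^d$ with obstacles that are periodic in the direction of motion and have independent random phases, a standard model for charge-density waves. The interface is kept at its depinning transition by an adiabatically pulled spring of stiffness $m^2$. For point obstacles, and for sawtooth obstacles of any strength, we identify the scaling limit of the interface as $m\to0$ in every dimension: it is $(1-\Delta)^{-1}$ applied to white noise. The roughness exponent equals $(4-d)/2$ for $d\le4$, and the interface is flat exactly if $d\ge5$. We also prove that the effective disorder correlator is the cusped parabola predicted by the functional renormalization group.
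\end{abstract}
\maketitle

\section{Introduction and the main result}\label{sec:intro}

This article is concerned with the shape of an elastic interface at the threshold between pinning and motion. For a class of random obstacle fields we determine its scaling limit and its roughness exponent, and we show that four is the critical dimension for roughness.

We start from the lattice equation of Dondl and Scheutzow~\cite{DS}. Following the usual procedure for placing the system at its critical point~\cite{Wiese}, we replace the constant driving force by a weak spring attached at height $w\in\R$:
\begin{equation}\label{eq:model}
\dot u_x=\dLap u_x-f(u_x-a_x)+m^2(w-u_x),\qquad x\in\Z^d.
\end{equation}
Here $\dLap u_x=\sum_{\norm{y-x}_1=1}(u_y-u_x)$ and $0<m\le1$. The phases $a_x$ are independent and uniform on $[0,1)$. The obstacle force $f$ has period one and is of one of the following two types.
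\begin{enumerate}[(a)]
\item \emph{Sawtooth obstacles}: $f(y)=\lambda y$ for $0<y\le1$, with any $\lambda>0$.
\item \emph{Point obstacles}: $f=Q\one_{\Z}$, with $Q\ge 2d+1$.
\end{enumerate}
A bounded function $u\colon\Z^d\to\R$ is called \emph{pinned} if the right hand side of~\eqref{eq:model} is non-positive at every site. There is a smallest pinned configuration, which we denote by $u=u(w)$. It is the first barrier met by an interface arriving from below, so $w\mapsto u(w)$ describes the motion when the spring is pulled infinitely slowly. The length $1/m$ is a cutoff, and the depinning transition is the limit $m\to0$.

\begin{theorem}\label{thm:main}
Let $d\ge1$. There is $\sigma\in(0,\infty)$, depending only on $d$ and $f$, such that for all $w\in\R$ and $\varphi\in C_c^\infty(\R^d)$
$$
m^{2+d/2}\sum_{x\in\Z^d}\varphi(mx)\,(u_x-\E u_x)\longrightarrow
\mathcal N\big(0,\sigma^2\norm{(1-\Delta)^{-1}\varphi}_{L^2}^2\big)
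$$
in distribution as $m\to0$. Likewise, the forces $\Phi_x=\dLap u_x+m^2(w-u_x)$ carried by the obstacles satisfy
$$
m^{d/2}\sum_{x\in\Z^d}\varphi(mx)\,(\Phi_x-\E\Phi_x)\longrightarrow\mathcal N\big(0,\sigma^2\norm{\varphi}_{L^2}^2\big).
$$
\end{theorem}

Thus the fluctuations of the interface on the length scale $1/m$ have the exact order $m^{-\zeta}$ with $\zeta=(4-d)/2$. The next result concerns the height at a single site. We write $\ell_m=\log(2/m)$. The constants $c,C>0$ depend only on $d$ and $f$.

\begin{theorem}\label{thm:var}
For all $0<m\le1$ we have
\begin{align*}
c\,m^{d-4}\le\Var u_0&\le C\,m^{d-4}\ell_m^2&&\text{if } d\le3,\\
c\,\ell_m\le\Var u_0&\le C\,\ell_m^2&&\text{if } d=4,\\
c\le\Var u_0&\le C&&\text{if } d\ge5.
\end{align*}
For $d\ge5$, the spectral density of $u$ lies between two constant multiples of $(m^2+\abs k^2)^{-2}$ on all of $[-\pi,\pi]^d$.
\end{theorem}

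The basic object of the functional renormalization group is the effective disorder correlator
$$
\Gamma_m(s)=m^4\sum_{x\in\Z^d}\Cov\big(u_0(w),u_x(w+s)\big).
$$
Its dependence on $s$ can be computed exactly.

\begin{theorem}\label{thm:cusp}
There are $\sigma_m,g_m>0$ such that
$$
\Gamma_m(s)=\sigma_m^2-\tfrac12\,g_m\,s(1-s),\qquad 0\le s\le1.
$$
As $m\to0$, we have $\sigma_m\to\sigma$, and $g_m$ converges to a finite limit, which is zero for $d\le4$.
\end{theorem}

\begin{remark}
All columns carry the same obstacles up to a shift, so no column is stronger than another. The white noise in Theorem~\ref{thm:main} is produced by the way in which the interface selects its pinned state. Theorem~\ref{thm:cusp} shows that for $d\le 4$ it acts as a static random force, since $\Gamma_m(s)$ becomes independent of $s$.
\end{remark}

Rigorous work on driven interfaces has mostly dealt with the two sides of the transition. Pinning at small force is proved in~\cite{DDS}, ballistic motion at large force in~\cite{DS}, and ballistic motion under a finite size criterion in~\cite{BT}; see~\cite{FI} for recent results on geometric flows. Roughness estimates are available for ground states~\cite{DEHP}, which solve a different, variational problem. Closest to the present article is the work of Kaspar and Mungan~\cite{KM}, who analyzed the threshold state of a one-dimensional model derived from sawtooth obstacles. We know of no earlier determination of the scaling limit or the roughness exponent at depinning for $d\ge2$.

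In physics, \eqref{eq:model} describes a charge-density wave~\cite{NF}. The generation of a static random force, the exponent $(4-d)/2$ and the parabolic correlator are predictions of perturbative renormalization~\cite{NM,LWC}. A connection with sandpiles was proposed in~\cite{NM}, and one with loop-erased walks is developed in~\cite{WF}.

Our proof begins with this connection. The forces $\Phi_x$ are, up to a constant, the heights of a stationary sandpile with real heights and dissipation~\cite{Gabrielov,JRS}. We code it by a spanning forest, using Dhar's burning algorithm~\cite{Dhar,MD} in the version of Cori and Le Borgne~\cite{CL}. Central limit theorems are known for the height-one field of the sandpile~\cite{Durre} and for local patterns of spanning trees~\cite{KW}. The full height, however, is not a local function of the forest. The main work consists in showing that its non-local dependence cancels, except along cycles whose total length per site is bounded. The device of moving the missing edge around a cycle is familiar from the study of the looping constant~\cite{LP}.

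In section~\ref{sec:forest} we derive the forest representation. Section~\ref{sec:cycles} contains the estimates for cycles, and section~\ref{sec:decomp} uses them to decompose the force. The theorems are proved in section~\ref{sec:appl}. Section~\ref{sec:conc} describes what remains open.

\section{Reduction to a spanning forest}\label{sec:forest}

Let $L=m^2-\dLap$. Put $\cL=\lambda L(\lambda+L)^{-1}$ in case (a) and $\cL=L$ in case (b). In both cases
$$
\cL\phi_x=\kappa\phi_x+\sum_{y\ne x}J_{xy}(\phi_x-\phi_y)
$$
with symmetric, translation invariant $J_{xy}\ge0$. In case (a), $J_{xy}=\lambda^2(\lambda+L)^{-1}(x,y)$. The inverse $G=\cL^{-1}$ is $L^{-1}+\lambda^{-1}$ or $L^{-1}$, respectively.

The following hold uniformly in $m$: $\kappa\asymp m^2$, the symbol of $\cL$ is comparable to $m^2+\abs k^2$, $J_{xy}\le Ce^{-c\abs{x-y}}$, and $J_{xy}\ge c$ for nearest neighbors. Both $J$ and the quadratic form $G$ are non-decreasing as $m\downarrow0$.

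\begin{notation}
We use the following conventions.
\begin{itemize}
\item An \emph{edge} is a pair $e=\{x,y\}$ with $J_e=J_{xy}>0$. We set $\bar J=\sum_yJ_{0y}$, and $J(T)=\prod_{e\in T}J_e$ for a set of edges $T$.
\item \emph{The walk} jumps from $x$ to $y$ with probability $J_{xy}/(\bar J+\kappa)$ and is killed with probability $\kappa/(\bar J+\kappa)$.
\item For finite $D\subset\Z^d$, $G[D]$ is the corresponding principal submatrix and $\nu_D=G[D]^{-1}\one\ge0$ is the equilibrium measure. Then $G\nu_D$ is the probability of hitting $D$. The capacity $\cp D=\sum_x\nu_D(x)$ is increasing in $D$ and at most $\abs D/G(0,0)\le C\abs D$. If $D'\subset D$, then $\nu_D\le\nu_{D'}$ on $D'$.
\item $S_X(k)=\sum_z\Cov(X_0,X_z)e^{-ik\cdot z}$ is the spectral density of a stationary field $X$.
\end{itemize}
\end{notation}

For finite $\Lambda\subset\Z^d$ let $\kappa_x=\kappa+\sum_{y\notin\Lambda}J_{xy}$. Give a rooted spanning forest of $\Lambda$ the weight $\prod_{\text{edges}}J_e\prod_{\text{roots}}\kappa_x$. By the matrix-tree theorem, these weights add up to $\det\cL[\Lambda]$. As $\Lambda\uparrow\Z^d$, the resulting random forests converge to a forest $\F$ on $\Z^d$. We need three standard facts; see~\cite[Chapter 4]{LyonsPeres}.
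\begin{enumerate}[(F1)]
\item The paths to the roots are generated by successive loop-erasures of the walk, stopped when it is killed or hits an earlier path~\cite{Wilson}.
\item For a finite set of edges $T$, with gradients $\nabla_e=\one_x-\one_y$,
$$
\P(T\subset\F)=J(T)\det\big(\ip{\nabla_e}{G\nabla_{e'}}\big)_{e,e'\in T};
$$
see~\cite{BP}. This is non-decreasing as $m\downarrow0$. By Fischer's inequality, $\P(T\cup T'\subset\F)\le\P(T\subset\F)\P(T'\subset\F)$ for disjoint $T,T'$.
\item The indicators of the edges are negatively associated~\cite{FM}.
\end{enumerate}

Let $\mathcal T$ be the tree containing $0$. For a set of $n$ vertices, the probability that the walk from $x$ first hits it at step $N$, summed over $x$, is at most $n(1-c\kappa)^N$ by symmetry. Moreover,
$$
\sum_Nn(1-c\kappa)^N(n+N+\kappa^{-1})^j\le C_j\kappa^{-1}(n+\kappa^{-1})^{j+1}.
$$
Attaching three paths to the path from $0$ by (F1) therefore gives
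\begin{equation}\label{eq:third}
\E\abs{\mathcal T}^3\le C\kappa^{-6}.
\end{equation}
In particular all trees are finite. We write $p(x)$ for the parent of $x$. The \emph{top} of a subtree of $\F$ is its vertex closest to the root.

Independently of $\F$, attach independent uniform variables on $[0,1]$ to all vertices and edges. Those at the vertices are denoted by $U_x$, and those at the edges are called \emph{labels}. Let $t_x$ be the value of $U$ at the root of the tree of $x$. For an edge $e=\{x,y\}$ define $I_{xy}$ and $I_{yx}$ as follows.
\begin{itemize}
\item If $p(x)=y$, then $I_{xy}=U_x$ and $I_{yx}=0$.
\item If $x$ and $y$ lie in different trees, then $I_{xy}=\one\{t_y<t_x\}$.
\item Otherwise $e\notin\F$ closes a cycle. Let $e^*$ be the edge of this cycle with the largest label. If $e^*=e$, then $I_{xy}=I_{yx}=0$. If not, deleting $e^*$ from $\F$ separates exactly one end of $e$, say $x$, from the root. Then $I_{xy}=1$ and $I_{yx}=0$.
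\end{itemize}

\begin{lemma}\label{lem:rep}
The smallest pinned configuration exists. With $\xi(w)=\max f-\Phi$ it is given by $u(w)=w+L^{-1}(\xi(w)-\max f)$. For $0\le s\le1$, the pair $(\xi(w),\xi(w+s))$ has the same law as $\big(\xi,\ \xi+\cL(\one\{t<s\}-s)\big)$, where
\begin{equation}\label{eq:xi}
\xi_x=\kappa t_x+\sum_yJ_{xy}I_{xy}.
\end{equation}
\end{lemma}

\begin{proof}
We first reduce the problem to finding the smallest bounded $\phi$ with
\begin{equation}\label{eq:phi}
\phi_x\in a_x+\Z,\qquad \xi_x:=\cL(\phi-w)_x+\max f\ge0 .
\end{equation}
In case (b), round a pinned configuration down to the obstacles. At a site that was not on an obstacle, the force was non-positive and grows by at most $2d+m^2\le Q$. At the other sites it does not grow. So the result is pinned, which is condition~\eqref{eq:phi}.

In case (a), put $u^\phi=w+\lambda(\lambda+L)^{-1}(\phi-w)$. This is increasing in $\phi$, and
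$$
-L(u^\phi-w)=\lambda(u^\phi-\phi)=\lambda-\xi.
$$
If $\xi\ge0$, then $u^\phi\le\phi+1$. Hence $\lambda(u^\phi-\phi)\le f(u^\phi-a)$, and $u^\phi$ is pinned. Conversely, let $u$ be pinned and let $\phi_x$ be the last point of $a_x+\Z$ strictly below $u_x$. Then $(\lambda+L)(u-w)\ge\lambda(\phi-w)$. Thus $u^\phi\le u\le\phi+1$, and $\xi\ge0$.

By the maximum principle, bounded solutions of~\eqref{eq:phi} satisfy $\phi\ge w-\max f/\kappa$. Fix $\phi$ at this value outside a finite set $\Lambda$, and impose~\eqref{eq:phi} in $\Lambda$. The solutions obey the same lower bound and are closed under minima. They exist, since $a+n$ solves~\eqref{eq:phi} for a large integer $n$. So there is a smallest solution $\phi^\Lambda$. It increases with $\Lambda$, and its limit is the smallest bounded solution on $\Z^d$. By (F1), it now suffices to prove the lemma in $\Lambda$, with $\kappa_x$ in place of $\kappa$.

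Let $K$ be the set of $\xi\in[0,\infty)^\Lambda$ such that $\xi-\cL[\Lambda]n$ has a negative entry for every non-zero $n\in\N_0^\Lambda$. Since smallest solutions exist and are unique, $K$ is a fundamental domain of the lattice $\cL[\Lambda]\Z^\Lambda$. As $a$ is uniform modulo $\Z^\Lambda$, the vector $\xi$ belonging to $\phi^\Lambda$ is uniform on $K$. The volume of $K$ is $\det\cL[\Lambda]$.

Given $\xi\in K$ and the labels, run the following procedure. A site burns when the amount it has received exceeds $\xi_x$. If there is an unused edge from a burnt to an unburnt site, the one with the smallest label delivers $J_e$ to its unburnt end. If there is none, a clock $t\in[0,1]$ advances, and each site receives mass at rate $\kappa_x$. A site burnt by the clock becomes a root, and $U_x$ is the time on the clock. A site burnt by an edge takes the other end as its parent, and $U_x$ is the fraction of $J_e$ that it needed.

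Every site burns. Indeed, a non-empty set $S$ left at the end would satisfy $\xi-\cL[\Lambda]\one_S\ge0$.

Next we check~\eqref{eq:xi}. The first two rules for $I$ are clear. For the third, suppose that $e^*\neq e$ lies on the path from $x$ to the top of the cycle. By the choice of the smallest label, the path to $y$ and then $e$ are used before $e^*$. So $x$ receives $J_e$ before it burns. If $e^*=e$, both paths are used first and $e$ is never used.

For a fixed forest, the map $U\mapsto\xi$ in~\eqref{eq:xi} is piecewise affine. Its linear part is triangular, with determinant equal to the weight of the forest. The images of these maps cover $K$, and the weights add up to the volume of $K$. Up to null sets, we therefore have a bijection under which the uniform law on $K$ corresponds to the law of $(\F,U)$.

Finally, raising $w$ by $s$, together with the boundary values, lowers $\xi_x$ by $\kappa_xs$. Then $\phi^\Lambda$ must increase at each site burnt before time $s$, by induction along the procedure. Increasing it by one at exactly these sites restores~\eqref{eq:phi}, because no site receives more than $\cL(x,x)$ in total. This gives the joint law.
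\end{proof}

The proof shows that the avalanches during one period of the driving are exactly the trees of $\F$, and that they occur at independent uniform times.

\begin{remark}\label{rem:mixing}
All fields below are sums of bounded terms attached to vertices and of terms of size $O(J_e)$ attached to edges $e$. Each term is determined by the paths from that vertex or edge to the roots, together with the associated labels and variables $U$. It may be spread over the vertices of these paths. By (F1), the paths have exponential tails, and two distant terms can be coupled to independent copies up to an exponentially small probability. Hence, for \emph{fixed} $m$, all sums of covariances converge absolutely. The issue is uniformity in $m$.
\end{remark}

\section{Estimates for cycles}\label{sec:cycles}

\begin{lemma}\label{lem:det}
Let $T$ be a tree with finite vertex set $D$, and let $x\in D$. Then
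\begin{equation}\label{eq:one}
\P(T\subset\F\text{ with top }x)=J(T)\det G[D]\,\nu_D(x).
\end{equation}
Let $T'$ be a second tree, with vertex set $D'$ disjoint from $D$, and write
$$
G[D\cup D']^{-1}=\begin{pmatrix}P&-B\\-B^{\mathsf T}&P'\end{pmatrix}.
$$
Then $B\ge0$, and the probability that $T,T'\subset\F$ with tops $x,x'$ equals
\begin{equation}\label{eq:two}
J(T)J(T')\det G[D\cup D']\,\big((P\one)_x(P'\one)_{x'}-(B\one)_x(B^{\mathsf T}\one)_{x'}\big).
\end{equation}
\end{lemma}

\begin{proof}
We work in finite volume and pass to the limit. In the matrix-tree theorem, prescribing $p(v)=v'$ amounts to replacing row $v$ of $\cL$ by $J_{vv'}(\one_v-\one_{v'})$. Do this for all vertices of the trees other than the tops, and take the Schur complement onto $D$, or onto $D\cup D'$.

The new rows are unchanged. The rows of the tops become rows of $G[D]^{-1}$, or of $G[D\cup D']^{-1}$; these matrices have non-positive off-diagonal entries. After normalization, the eliminated block contributes $\det G[D]$, or $\det G[D\cup D']$. Adding all columns of each tree to the column of its top gives the formulas.
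\end{proof}

A \emph{cycle} $\gamma$ is a directed simple cycle with $\abs\gamma\ge2$ vertices. We write $x^+$ for the successor of $x$ on $\gamma$, $D(\gamma)$ for the diameter in the maximum norm, and $\mu_\gamma=\nu_\gamma/\cp\gamma$. Define
\begin{align*}
\chi(\gamma,x)&=J_{xx^+}\one\{p(v)=v^+\text{ for all }v\in\gamma\setminus\{x\}\},
&\chi(\gamma)&=\sum_{x\in\gamma}\chi(\gamma,x),\\
\eta(\gamma)&=J_{e^*}\one\{\gamma\setminus e^*\subset\F\},
&q(\gamma)&=\E\chi(\gamma),
\end{align*}
where $e^*$ is the edge of $\gamma$ with the largest label. If $\abs\gamma=2$, then $\gamma$ traverses one edge twice and $\gamma\setminus e$ means this edge; in that case $\eta(\gamma)=\chi(\gamma)$. By~\eqref{eq:one}, for every edge $e$ of $\gamma$,
\begin{equation}\label{eq:q}
q(\gamma)=J_e\,\P(\gamma\setminus e\subset\F)=\E\eta(\gamma),\qquad \E\chi(\gamma,x)=\mu_\gamma(x)q(\gamma).
\end{equation}
We also note that
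\begin{equation}\label{eq:Pi}
\Pi_x:=\sum_{\gamma\ni x}\chi(\gamma,x)=\sum_{y\text{ descendant of }x}J_{xy}\le\bar J.
\end{equation}
A starred sum runs over translation classes, of cycles or of pairs of cycles. The symbol $\varepsilon(r)$ stands for a bounded function that does not depend on $m$ and tends to zero as $r\to\infty$.

\begin{lemma}\label{lem:sum}
The weights $q(\gamma)$ increase to limits $q_0(\gamma)$ as $m\downarrow0$, and
\begin{equation}\label{eq:sum}
\ssum_\gamma\abs\gamma\,q_0(\gamma)\le C.
\end{equation}
Moreover, for $r\ge1$,
\begin{equation}\label{eq:tail}
\ssum_{D(\gamma)\ge r}q(\gamma)\le Cr^{-2}e^{-cmr}.
\end{equation}
For $d\ge3$ the left hand side is also at most $Cr^{2-d}$.
\end{lemma}

\begin{proof}
Monotonicity follows from (F2). Use~\eqref{eq:q} with the edge leaving $0$. Since two vertices are joined by at most one path in $\F$,
$$
\ssum_\gamma\abs\gamma q(\gamma)=\sum_{\gamma\ni0}q(\gamma)=\sum_yJ_{0y}\P(y\in\mathcal T)\le\bar J .
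$$
This proves~\eqref{eq:sum}.

For~\eqref{eq:tail}, erase loops chronologically from the walk started at $0$. The expected number of times at which the current erased path equals a given self-avoiding path $\pi$ is $(\bar J+\kappa)J(\pi)\det G[\pi]$; see~\cite[Chapter 9]{LL}. The cycle $\gamma$ is erased when $\pi$ consists of a path $\pi_1$ to some $x\in\gamma$ followed by all but the last step of $\gamma$, and the walk then takes this step.

Now $\det G[\pi]$ is $\det G[\gamma]$ times the determinant, on $\pi_1\setminus\{x\}$, of the Green function killed on $\gamma$. Summing over $\pi_1$ and $x$, we find that $\gamma$ is erased on average
$$
\Big(\prod_{v\in\gamma}J_{vv^+}\Big)\det G[\gamma]\;\P(\text{the walk hits }\gamma)
$$
times. The hitting probabilities of the translates of $\gamma$ add up to $\cp\gamma/\kappa$. So the expected number of erased translates of $\gamma$ is $q(\gamma)/\kappa$.

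Cut the walk into pieces, ending a piece when it first reaches distance $r$ from its starting point. Give the last step of a piece its own color, and give the other steps of that piece one further color. Colors appear in chronological order along the erased path. An erased cycle of diameter at least $4r$ contains the last step of a piece, or at least three colors. In either case a color of a completed piece disappears permanently. The number of such cycles is thus at most twice the number of completed pieces.

Let $\theta$ be the probability of completing a piece before being killed. For small $c$, the function $\sum_{i=1}^d\cosh(cmx_i)$ is superharmonic for the killed walk. Hence $\theta\,(d-1+\cosh(cmr))\le d$, and
$$
\ssum_{D(\gamma)\ge4r}q(\gamma)\le\frac{2\kappa\theta}{1-\theta}\le\frac{2d\kappa}{\cosh(cmr)-1}.
$$
This gives~\eqref{eq:tail}.

Finally, the left hand side of~\eqref{eq:tail} equals $\sum_{\gamma\ni0,\,D(\gamma)\ge r}\E\chi(\gamma,0)$. Such a cycle has a vertex at distance at least $r/2$ from $0$. By (F1), the sum is at most $\bar J$ times the largest probability of hitting $0$ from that distance, which is $O(r^{2-d})$ for $d\ge3$.
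\end{proof}

If $\chi(\gamma,x)\chi(\gamma',x')\ne0$, then both cycles follow the forest upwards to their tops. Consequently,
\begin{equation}\label{eq:tops}
\text{if they share a vertex, then }x'\in\gamma\text{ or }x\in\gamma'.
\end{equation}

\begin{lemma}\label{lem:theta}
Summing over pairs of cycles of length at least three that share an edge and whose union has diameter at least $r$, we have
$$
\ssum_{\gamma,\gamma'}\E\big[(\chi+\eta)(\gamma)\,(\chi+\eta)(\gamma')\big]\le\varepsilon(r).
$$
\end{lemma}

\begin{proof}
The pairs with the same edge set are covered by~\eqref{eq:sum}. For any other contributing pair, the union $\Theta$ consists of three paths between two branch points, and $\F\cap\Theta=\Theta\setminus\{e,e'\}$ is a spanning tree of $\Theta$.

Fix $\Theta$, the top $v$ of this tree, and the labels. By~\eqref{eq:one}, the quantity
$$
J_eJ_{e'}\,\P(\Theta\setminus\{e,e'\}\subset\F\text{ with top }v)
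$$
is the same for all spanning trees of $\Theta$. Only a bounded number of them contribute. Indeed, the missing edge of $\gamma$ either has the largest label or leaves the top of $\gamma$, and this top is $v$ or a branch point. The same holds for $\gamma'$.

On the other hand, in a depth-first spanning tree from $v$, both missing edges join a vertex to one of its ancestors. That tree contributes to $\chi(\gamma_1)\chi(\gamma_2)$ for two cycles with union $\Theta$. By~\eqref{eq:tops}, it thus suffices to bound the starred sum of $\E[\chi(\gamma_1)\chi(\gamma_2,x)]$ over $x\in\gamma_1$ and $D(\gamma_1)+D(\gamma_2)\ge r$.

By~\eqref{eq:Pi} and~\eqref{eq:sum}, the terms with $D(\gamma_1)\ge r'$ contribute at most $\varepsilon(r')$. Only $C(r')$ cycles of smaller diameter pass through a given vertex, so the remaining terms contribute at most $C(r')\varepsilon(r-r')$. Let $r\to\infty$ and then $r'\to\infty$.
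\end{proof}

\section{Decomposition of the force}\label{sec:decomp}

We introduce the stationary fields
\begin{align*}
Z_x&=\cL(t-\tfrac12)_x,&
R_x&=J_{xp(x)}(U_x-\tfrac12)\one\{x\text{ is not a root}\},\\
Y_x&=\tfrac12\sum_{\gamma\ni x}\mu_\gamma(x)\eta(\gamma),&
H_x&=\sum_{\gamma\ni x}\big(\chi(\gamma,x)-\mu_\gamma(x)\chi(\gamma)\big),
\end{align*}
and define $W$ by
\begin{equation}\label{eq:decomp}
\xi=\tfrac12(\bar J+\kappa)+Z+R-Y+W-\tfrac12H.
\end{equation}
The fields $Z$, $R$ and $Y$ will produce the Gaussian limit. In this section we show that $W$ and $H$ are negligible on the scale $1/m$.

Call a field \emph{tame} if $\sum_{\abs z\ge r}\abs{\Cov(X_0,X_z)}\le\varepsilon(r)$ for all $r\ge0$. Its spectral densities are then bounded and equicontinuous, uniformly in $m$. Set
$$
V_x=\xi_x-\tfrac12(\bar J+\kappa-\Pi_x)-Z_x-R_x .
$$
Let $\B_x$ be generated by the labels and by the parents and variables $U$ of all vertices other than $x$.

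\begin{lemma}\label{lem:switch}
For $X=V$ and for $X=Z$, we have $\E(X_x\mid\B_x)=0$, and $X$ is tame.
\end{lemma}

\begin{proof}
Given $\B_x$, an \emph{option} $\omega$ for $x$ is a pair $(y,U)$, where $y$ is not a descendant of $x$, or a pair $(\mathrm{root},U)$. Let $\rho_x$ be the measure on options given by $J_{xy}\,dU$ and $\kappa\,dU$, respectively. Its mass is $\bar J+\kappa-\Pi_x$, and the conditional law of the actual option $\omega_x$ is proportional to it. Put $t(\omega)=t_y$ in the first case and $t(\omega)=U$ in the second.

Write $\omega'\prec\omega$ in each of the following cases:
\begin{itemize}
\item $t(\omega')<t(\omega)$;
\item $y'=y$ and $U'<U$;
\item $y\ne y'$ lie in the same tree, and the largest label of the cycle through $y,x,y'$ lies on the path from $x$ via $y$ to the top.
\end{itemize}
For almost every pair, exactly one of $\omega'\prec\omega$ and $\omega\prec\omega'$ holds. Formula~\eqref{eq:xi} says that $\xi_x=\rho_x\{\omega':\omega'\prec\omega_x\}$. Therefore
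\begin{equation}\label{eq:anti}
X_x=\int\Psi(\omega_x,\omega')\,\rho_x(d\omega')
\end{equation}
with a bounded antisymmetric kernel $\Psi$. For $Z$ it is $t(\omega)-t(\omega')$. For $V$ it is
$$
\one\{\omega'\prec\omega\}-\tfrac12-\big(t(\omega)-t(\omega')\big)-(U-U')\one\{y=y'\},
$$
where the last term occurs only for two non-root options. Antisymmetry gives $\E(X_x\mid\B_x)=0$.

Now take $x\ne z$ and condition on everything except the options of $x$ and $z$. Then $x$ and $z$ each carry a tree of descendants. Call an option of $x$ \emph{inward} if it points into the tree of $z$, including $z$ itself. Call it \emph{outward} if it points into neither tree or is a root option. Let $A$ and $\alpha$ be the masses of the inward and outward options of $x$, and let $A'$ and $\alpha'$ be those for $z$. The pair of options has the product law, conditioned on not both being inward. Its normalizing constant is $N=\alpha\alpha'+\alpha A'+A\alpha'$.

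If $\omega_x$ is outward, let $X^\circ_x$ be the integral~\eqref{eq:anti} restricted to outward $\omega'$. Otherwise let $X_x^\circ=0$. Define $X_z^\circ$ in the same way. Since $X_x^\circ$ does not depend on the option of $z$, we have $\E X^\circ_xX_z=0$, and likewise $\E X_xX_z^\circ=0$. Antisymmetry gives $\E X^\circ_xX^\circ_z=0$. Moreover, $\abs{X_x-X_x^\circ}$ is at most $CA$ if $\omega_x$ is outward, and at most $C$ otherwise. Hence
$$
\abs{\E X_xX_z}=\abs{\E(X_x-X_x^\circ)(X_z-X_z^\circ)}\le C\,\E\frac{AA'(\alpha+\alpha')}{N}.
$$

The option of $z$ is inward with conditional probability $\alpha A'/N$. The sum $\sum_{\gamma\ni x,z}\chi(\gamma,x)$ equals $A$ in that case and vanishes otherwise. So the right hand side equals
$$
C\sum_{\gamma\ni x,z}\E\big(\chi(\gamma,x)+\chi(\gamma,z)\big).
$$
Summing over $z$ and using~\eqref{eq:sum} proves tameness.
\end{proof}

\begin{lemma}\label{lem:W}
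The field $W$ is tame, and $S_W(0)=0$.
\end{lemma}

\begin{proof}
With $N(\gamma)=\eta(\gamma)-\chi(\gamma)$, which vanishes for $\abs\gamma=2$, the definitions give
$$
W_x=V_x+\tfrac12\sum_{\gamma\ni x}\mu_\gamma(x)N(\gamma).
$$
If $x\notin\gamma$, then $N(\gamma)$ is $\B_x$-measurable, so $\E V_xN(\gamma)=0$. If $x\in\gamma$, then $\abs{\E V_xN(\gamma)}\le Cq(\gamma)$. The cross terms are thus controlled by~\eqref{eq:sum}.

Suppose that $\F$ contains all edges of $\gamma$ but one, and condition on the edge set $\F\cup\g$ with $\g=\gamma$, on the roots and on the labels. This determines the top of $\gamma$, and the missing edge is $e$ with probability proportional to $1/J_e$. Each of $\eta(\gamma)$ and $\chi(\gamma)$ equals $J_e$ for exactly one choice of $e$ and vanishes for the others. Hence $N(\gamma)$ has conditional mean zero.

If $\gamma'$ has no edge in common with $\gamma$, then changing the missing edge of $\gamma$ affects neither the missing edge nor the top of $\gamma'$. So $\E N(\gamma)N(\gamma')=0$. The remaining pairs are controlled by Lemma~\ref{lem:theta}, and $W$ is tame.

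For the second claim, write $X\equiv X'$ if $X_x-X'_x=\sum_y(M_{yx}-M_{xy})$ for a stationary transport $M$ of the kind described in Remark~\ref{rem:mixing}. If $X\equiv0$, then $\sum_z\Cov(X_0,X_z)=0$ by absolute convergence.

We have $H\equiv0$ and $Z\equiv\kappa(t-\frac12)$. The total contribution $J_e(I_{xy}+I_{yx})$ of an edge to~\eqref{eq:xi} is $J_e$, with two exceptions. It is $0$ if $e$ has the largest label on the cycle it closes. It is $J_e-J_e/2+R_x$ if $p(x)=y$. The field $Y$ distributes exactly these deficits $J_e$ and $J_e/2$, because a cycle of length at least three has two orientations. Therefore
$$
\xi\equiv\kappa t+\tfrac12\bar J+R-Y,
$$
and~\eqref{eq:decomp} gives $W\equiv0$.
\end{proof}

Split $Y=Y^{<r}+Y^{\ge r}$ according to the diameter of the cycles.

\begin{lemma}\label{lem:Y}
For $h\in\ell^2(\Z^d)$ we have $\Var\ip h{Y^{\ge r}}\le\varepsilon(r)\norm h_2^2$. The same bound with a constant in place of $\varepsilon(r)$ holds for $Y$ and $Y^{<r}$.
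\end{lemma}

\begin{proof}
We may treat cycles of length two separately. Splitting $h$ into its positive and negative parts, we may assume $h\ge0$. Given the labels, $\eta(\gamma)$ has mean $q(\gamma)$. By (F2), it is negatively correlated with $\eta(\gamma')$ if the two cycles share no edge. So the variance is at most
$$
\sum\ip h{\mu_\gamma}\ip h{\mu_{\gamma'}}\,\E\,\eta(\gamma)\eta(\gamma'),
$$
summed over pairs of cycles in the given range that share an edge. Apply the Cauchy--Schwarz inequality to the sum over simultaneous translations, and then use Lemma~\ref{lem:theta} and~\eqref{eq:sum}.
\end{proof}

The field $H$ records the positions of the tops on their cycles. These depend on distant parts of the forest, and negative association gives no information about them. We use the exact formula~\eqref{eq:two} instead.

\begin{lemma}\label{lem:H}
We have $S_H(k)\le C(1+\abs k^2/m^2)$. For every fixed $M$,
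$$
\sup_{\abs k\le Mm}S_H(k)\to0\qquad\text{as }m\to0 .
$$
In addition, $S_H(k)$ is at most $C(\ell_m+\abs k^2\ell_m^2/m)$ for $d=3$, at most $C\ell_m$ for $d=4$, and at most $C$ for $d\ge5$.
\end{lemma}

\begin{proof}
Let $h_x=e^{ik\cdot x}$, and put
$$
b_\gamma(x)=h_x-\sum_v\mu_\gamma(v)h_v,\qquad H_\gamma=\sum_{x\in\gamma}b_\gamma(x)\chi(\gamma,x).
$$
Then $\E H_\gamma=0$ by~\eqref{eq:q}, and $\abs{b_\gamma}\le C\omega(\gamma)$ with $\omega(\gamma)=\min\{1,\abs kD(\gamma)\}$. Moreover, $S_H(k)$ is the starred sum of $\E H_\gamma\overline{H_{\gamma'}}$ over all pairs.

By~\eqref{eq:tops} and~\eqref{eq:Pi}, the pairs that share a vertex contribute at most
$$
C\ssum_\gamma\omega(\gamma)\abs\gamma q_0(\gamma).
$$
This is bounded, and it tends to zero as $k\to0$.

Now let $\gamma$ and $\gamma'$ be vertex-disjoint. We mark quantities belonging to $\gamma'$ by a prime, abbreviate $\cp=\cp\gamma$, and use the notation of Lemma~\ref{lem:det}. Let $b=\one^{\mathsf T}B\one$, and let $\alpha,\alpha'$ be the masses that $\nu_{\gamma\cup\gamma'}$ gives to $\gamma,\gamma'$. Summing the last factor of~\eqref{eq:two} over $x,x'$ gives
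$$
N=(\alpha+b)(\alpha'+b)-b^2=\alpha\alpha'+b(\alpha+\alpha').
$$
The expression~\eqref{eq:two} depends on the trees only through their vertex sets and weights. Hence (F2) shows that $\E\chi(\gamma)\chi(\gamma')\le qq'$.

Let $\psi$ be the probability of hitting $\gamma$, regarded as a function on $\gamma'$, and define $\psi'$ symmetrically. Then $\psi=(P')^{-1}B^{\mathsf T}\one$, and Schur's formula gives $\nu_\gamma=P\one-B\psi$. Since $b_\gamma^{\mathsf T}\nu_\gamma=0$, we get $b_\gamma^{\mathsf T}P\one=b_\gamma^{\mathsf T}B\psi$. In $\E H_\gamma\overline{H_{\gamma'}}$, the last factor of~\eqref{eq:two} is therefore replaced by
$$
(b_\gamma^{\mathsf T}B\psi)(\bar b_{\gamma'}^{\mathsf T}B^{\mathsf T}\psi')-(b_\gamma^{\mathsf T}B\one)(\bar b_{\gamma'}^{\mathsf T}B^{\mathsf T}\one).
$$
We have $0\le1-\psi_y\psi'_{y'}\le(1-\psi_y)+(1-\psi'_{y'})$. So this expression has modulus at most $C\omega\omega'bs$, where
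$$
s=\one^{\mathsf T}B(\one-\psi)+\one^{\mathsf T}B^{\mathsf T}(\one-\psi')=(\cp-\alpha)+(\cp'-\alpha').
$$
We conclude that
\begin{equation}\label{eq:pair}
\abs{\E H_\gamma\overline{H_{\gamma'}}}\le C\omega\omega'\,qq'\,\frac{bs}N .
\end{equation}

To estimate $s$, put $\bar G=\ip{\mu_\gamma}{G\mu_{\gamma'}}$. We have $\cp=\ip{G\nu_\gamma}{\nu_{\gamma\cup\gamma'}}$, and $\nu_{\gamma\cup\gamma'}\le\nu_{\gamma'}$ on $\gamma'$. Thus
\begin{equation}\label{eq:alpha}
\cp-\alpha\le\ip{\nu_\gamma}{G\nu_{\gamma'}}=\cp\cdot\cp'\cdot\bar G,
\end{equation}
and the same bound holds for $\cp'-\alpha'$. As $\alpha+\alpha'\ge\max\{\cp,\cp'\}$, it follows that
\begin{equation}\label{eq:near}
bs/N\le2\min\{\cp,\cp'\}\,\bar G.
\end{equation}
If $\psi,\psi'\le\frac12$, then $b\le s$. In that case~\eqref{eq:alpha} also gives $\alpha\ge\cp/2$ and $\alpha'\ge\cp'/2$, so that
\begin{equation}\label{eq:far}
bs/N\le16\,\cp\cdot\cp'\cdot\bar G^2.
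\end{equation}

Let $\Sigma(\gamma,\gamma')$ be the sum of $bs/N$ over the translates of $\gamma'$ that are disjoint from $\gamma$. By symmetry we may assume $D'\le D$. Since $\sum_zG(0,z)=1/\kappa$, \eqref{eq:near} gives
\begin{equation}\label{eq:S1}
\kappa\Sigma\le2\cp'\le C\abs{\gamma'}.
\end{equation}
For $d\ge3$, the Green function of the walk without killing is comparable to $(1+\abs x)^{2-d}$, uniformly in $m$. Hence $\psi,\psi'\le\frac12$ once the cycles are further apart than $CD$. Using~\eqref{eq:near} for the other translates and~\eqref{eq:far} for these, we obtain
\begin{equation}\label{eq:S2}
\Sigma\le C\abs{\gamma'}D^2+16\,\cp\cdot\cp'\cdot\norm{G(0,\cdot)}_2^2 .
\end{equation}

By~\eqref{eq:pair}, \eqref{eq:S1} and~\eqref{eq:tail}, the disjoint pairs with $D\ge r$ contribute at most
$$
\frac{C\abs k^2}{m^2}\ssum_{\gamma'}q'\abs{\gamma'}D'\ssum_{D\ge\max\{D',r\}}qD
\le\frac{C\abs k^2}{m^2}\ssum_{\gamma'}\frac{q_0'\abs{\gamma'}D'}{\max\{D',r\}}
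\le\frac{\abs k^2}{m^2}\,\varepsilon(r).
$$
With $r=1$ this proves the first claim.

For the second claim, it remains to see that $\kappa\Sigma\to0$ for each of the finitely many pairs of classes with $D<r$. For $d\le2$ this follows from~\eqref{eq:S1}, because $G(0,0)\to\infty$ and hence $\cp'\to0$. For $d\ge3$ it follows from~\eqref{eq:S2}, because $\norm{G(0,\cdot)}_2^2$ is $O(1/m)$, $O(\ell_m)$ or $O(1)$ for $d=3$, $d=4$ or $d\ge5$.

Finally, for $d\ge3$, \eqref{eq:pair} and~\eqref{eq:S2} give
$$
S_H(k)\le C+C\ssum_\gamma qD^2+C\norm{G(0,\cdot)}_2^2\Big(\ssum_\gamma q\,\omega\cp\Big)^2.
$$
By Lemma~\ref{lem:sum}, the first sum is $O(\ell_m)$, and it is bounded for $d\ge5$. The second sum is bounded by~\eqref{eq:sum}. For $d=3$, a cutoff function at scale $D$ shows that $\cp\le C(D+m^2D^3)$. The second sum is then $O(\abs k\ell_m)$ by~\eqref{eq:tail}.
\end{proof}

\section{Application to the interface}\label{sec:appl}

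\begin{proof}[Proof of Theorem~\ref{thm:var}]
Condition on the forest, the labels and the variables $U$ at the roots. By~\eqref{eq:xi}, $\xi-R$ is then fixed, and the $R_x$ are independent and centered. Hence
$$
S_\xi(k)\ge\Var R_0=\frac1{24}\sum_yJ_{0y}^2\,\P(\{0,y\}\in\F)\ge c,
$$
where we used (F2) for a nearest neighbor edge. By~\eqref{eq:decomp} and Lemmas~\ref{lem:switch}--\ref{lem:Y}, we also have $S_\xi\le C+CS_H$. By Lemma~\ref{lem:rep}, the spectral density of $u$ is comparable to $S_\xi(k)(m^2+\abs k^2)^{-2}$. Integrate over $k$, using the first bound of Lemma~\ref{lem:H} for $d\le2$ and the additional bounds for $d\ge3$.
\end{proof}

Before proving the other two theorems, we examine $Z$ and $Y$. Let $\tau(z)=\P(z\in\mathcal T)$. This is a sum over paths, so by (F2) it converges as $m\downarrow0$. We have $\Cov(Z_0,Z_z)=\frac1{12}\cL^2\tau(z)$, and $Z$ is tame. Therefore
\begin{equation}\label{eq:g}
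g_m:=\kappa^2\,\E\abs{\mathcal T}=12\,S_Z(0)
\end{equation}
converges to a finite limit. Moreover,
$$
\frac1{12}=\Var t_0\ge c\int\frac{S_Z(k)}{(m^2+\abs k^2)^2}\,dk.
$$
Since $S_Z$ is equicontinuous, the limit of $g_m$ must be zero for $d\le4$.

The field $Y^{<r}$ is a bounded local function of the labels and of the indicators $X_e=\one\{e\in\F\}$ of edges of length less than $r$. Let $F$ and $F'$ be real functions of disjoint sets of these indicators, with Lipschitz constants $l_e$ and $l'_e$ in the individual variables. The functions $\sum l_eX_e\pm F$ are increasing, and similarly for $F'$. So (F3) gives Newman's inequality~\cite{Newman},
\begin{equation}\label{eq:newman}
\abs{\Cov(F,F')}\le\sum_{e\ne e'}l_el'_{e'}\abs{\Cov(X_e,X_{e'})}.
\end{equation}
By (F2), $\abs{\Cov(X_e,X_{e'})}=J_eJ_{e'}\ip{\nabla_e}{G\nabla_{e'}}^2$ for $e\ne e'$. For fixed $r$, these covariances are summable over $e'$ with tails that are small uniformly in $m$. Indeed, the corresponding Fourier multipliers are bounded and converge almost everywhere as $m\to0$, and hence in $L^2$.

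It follows that $Y^{<r}$ is tame. The number $S_{Y^{<r}}(0)$ does not involve the measures $\mu_\gamma$, and it converges by (F2). Lemma~\ref{lem:Y} now shows that $S_Y$ is equicontinuous and that $S_Y(0)$ converges.

Given the forest and the labels, $Z$ and $R$ are centered and independent of each other, while $Y$ is fixed. As $S_W(0)=S_H(0)=0$, we obtain
\begin{equation}\label{eq:sigma}
\sigma_m^2:=S_\xi(0)=S_Z(0)+\Var R_0+S_Y(0)\longrightarrow\sigma^2\in(0,\infty).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
By Lemma~\ref{lem:rep}, $\Gamma_m(s)=\sum_x\Cov(\xi_0(w),\xi_x(w+s))$, and $\xi(w+s)$ has the same law as $\xi(w)$. So $2\sigma_m^2-2\Gamma_m(s)$ is the spectral density at zero of $\cL(\one\{t<s\}-s)$. The field $\one\{t<s\}$ has covariance $s(1-s)\tau(z)$, so this density equals $g_ms(1-s)$. The remaining claims are~\eqref{eq:sigma} and the statements following~\eqref{eq:g}.
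\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:rep}, both statements concern $\ip h{\xi-\E\xi}$, with $h=m^{2+d/2}L^{-1}[\varphi(m\,\cdot)]$ or $h=m^{d/2}\varphi(m\,\cdot)$. The norm $\norm h_2$ converges to the $L^2$-norm appearing in the theorem, and
$$
\norm h_\infty\le C_\varphi m^{d/2},\qquad
\norm{\cL h}_\infty\le C_\varphi m^{2+d/2},\qquad
\norm{\cL h}_1\le C_\varphi m^{2-d/2}.
$$
In particular $\norm{\cL h}_2\le C_\varphi m^2$, that is, $\int\abs k^4\abs{\hat h}^2\,dk\le C_\varphi m^4$. For a field $X$ with bounded equicontinuous spectral densities, this gives
$$
\Var\ip hX=S_X(0)\norm h_2^2+o(1).
$$
So $\Var\ip hW\to0$ by Lemma~\ref{lem:W}. By Lemma~\ref{lem:H}, the frequencies $\abs k\le Mm$ contribute $o(1)$ to $\Var\ip hH$, and the others contribute $O(M^{-2})$. Hence $\Var\ip hH\to0$ as well.

In view of~\eqref{eq:decomp} and~\eqref{eq:sigma}, two things remain to be shown. First, $\ip h{Y-\E Y}$ is asymptotically normal with its own variance. Second, given the forest and the labels, $\ip h{Z+R}$ is asymptotically normal with its unconditional variance.

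For the first, Lemma~\ref{lem:Y} allows us to replace $Y$ by $Y^{<r}$ with $r$ fixed. Partition $\Z^d$ into cubes of side $n$, and discard the sites within distance $2r$ of the boundary of their cube. By Lemma~\ref{lem:Y}, the discarded part has variance $O(r/n)+o(1)$ as $m\to0$.

The remaining sums over different cubes involve disjoint sets of edges and labels. Exponentiate them, average over the labels, and apply~\eqref{eq:newman} to real and imaginary parts, one cube at a time. The characteristic function of the total then differs from the product of the individual characteristic functions by at most
$$
C\sum_{\text{cubes }K}\ \max_Kh^2\sum_{e\subset K,\ e'\not\subset K}\abs{\Cov(X_e,X_{e'})}.
$$
Here $C$ may depend on $r$ and on the argument of the characteristic function. This bound tends to zero if we let $m\to0$ and then $n\to\infty$. A bound of the same form applies to the difference between the variance of the total and the sum of the variances. Each summand is $O(n^dm^{d/2})$, so Lindeberg's theorem completes the first step.

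For the second, write $\ip h{Z+R}=\sum_x\beta_x(U_x-\frac12)$. Here $\beta_x=h_xJ_{xp(x)}$ if $x$ is not a root, and $\beta_x=\sum_{y\in T}(\cL h)_y$ if $x$ is the root of the tree $T$. By Lindeberg's theorem, it suffices that $\max\abs{\beta_x}\to0$ and $\sum\beta_x^2-\E\sum\beta_x^2\to0$ in probability.

Over the non-roots, the maximum is $O(m^{d/2})$. The sum of squares equals
$$
\sum_{\{x,y\}\in\F}\tfrac12J_{xy}^2(h_x^2+h_y^2)+o(1),
$$
and by (F2) the last sum has variance at most $C\norm h_\infty^2\norm h_2^2\to0$.

For $d\le4$ the roots are negligible, because $S_Z(0)\to0$. For $d\ge5$, \eqref{eq:third} gives
$$
E_4:=\E\sum_T\Big(\sum_{y\in T}\abs{\cL h}_y\Big)^4\le\norm{\cL h}_1\norm{\cL h}_\infty^3\,\E\abs{\mathcal T}^3\le C_\varphi m^{d-4}\to0 .
$$
This controls the maximum over the roots.

It remains to bound the variance of $\sum_{\text{roots}}\beta_x^2$. Let $\delta(x,x',y,y')$ be $\tau(x-x')\tau(y-y')$ minus the probability that $x,x'$ lie in one tree and $y,y'$ in another. Applying (F2) to the connecting paths shows that $\delta\ge0$. The variance equals
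$$
\sum(\cL h)_x(\cL h)_{x'}(\cL h)_y(\cL h)_{y'}\,\big(\P(\text{all four lie in one tree})-\delta\big).
$$
With $\abs{\cL h}$ in place of $\cL h$, this expression is still a variance and so is non-negative. The terms containing $\delta$ therefore add up to at most $E_4$ in absolute value. The variance is thus at most $2E_4$, which finishes the proof.
\end{proof}

\section{Conclusions}\label{sec:conc}

For periodic obstacles with random phases, the interface at the depinning transition behaves on large scales like a linear elastic medium under a static white noise force. This holds in every dimension and, for sawtooth obstacles, at every strength of the disorder. By~\eqref{eq:sigma}, the intensity of the noise is determined by the spanning forest.

We expect that the upper bounds in Theorem~\ref{thm:var} can be improved to match the lower bounds for $d\le4$. Smooth periodic profiles such as the sine are predicted to have the same limit, but they do not reduce to~\eqref{eq:phi} and are not covered here. Neither are obstacles that are independent also in the direction of motion. These belong to a different universality class, with a non-Gaussian limit expected for $d<4$~\cite{LWC}.

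\end{document}
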